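\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\EE{\varepsilon}
\newcommand\CC{\mathcal{C}}
\newcommand\Sol{\mathcal{S}}
\newcommand\LL{\mathcal{L}}
\newcommand\one{\mathbf{1}}
\newcommand\TT{\mathbf{T}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Pinch-off of rotating patches]{Pinch-off of rotating vortex patches for the quasi-geostrophic shallow-water equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
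We determine how the branches of simply-connected rotating patches of the quasi-geostrophic shallow-water equations terminate when the Rossby deformation length $\EE^{-1}$ is small compared with the patch. For every $m\geq2$ and all large $\EE$, the whole connected branch of $m$-fold patches issuing from the Rankine vortex is bounded and non-compact, and it degenerates only by self-contact. The outer corners seen for the Euler equations never form. For $m=2$ every limiting state is a dumbbell: two teardrops with right-angled tips which touch at the centre of rotation and nowhere else. This confirms, for large $\EE$, the computations of Polvani, Zabusky and Flierl and of P{\l}otka and Dritschel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the far ends of the bifurcation diagram of rotating patches for the quasi-geostrophic shallow-water (QGSW) equations
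\begin{equation}\label{qgsw}
\partial_tq+v\cdot\nabla q=0,\qquad v=\nabla^\perp\psi,\qquad \psi=(\Delta-\EE^2)^{-1}q\qquad\text{in }\R^2 .
\end{equation}
Here $q$ is the potential vorticity, $\EE^{-1}$ is the Rossby deformation length, and $\EE=0$ gives the Euler equations. A rotating patch, or V-state, is a solution $q(t)=\one_{e^{i\Omega t}D}$. We fix the area of $D$ to be $\pi$, so that $\EE$ measures the size of the vortex in units of the deformation length.

For the Euler equations, branches of $m$-fold V-states emanating from the disc were computed by Deem and Zabusky \cite{DZ} and constructed by Burbea \cite{Bur}. For $m\geq3$ they are seen numerically to end in patches with $m$ outward right-angled corners \cite{WOZ}, whereas the two-fold branch consists of Kirchhoff's ellipses and is unbounded. Hassainia, Masmoudi and Wheeler \cite{HMW} continued these branches until the angular velocity of the fluid in the rotating frame becomes arbitrarily small somewhere on the boundary. Garc\'{\i}a and Haziot \cite{GH} obtained a related alternative for vortex pairs. Wang, Zhang and Zhou \cite{WZZ} classified the singular points of Lipschitz V-states. Recently Huang, Tong and Zheng \cite{HTZ} constructed V-states with corners for $m\geq12$, by a fixed-point method which does not place them on a branch. The monograph \cite{Hm} describes the limiting geometry of the branches as one of the challenges of the subject.

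For \eqref{qgsw} the computations show something different. Polvani, Zabusky and Flierl \cite{PZF}, and later P{\l}otka and Dritschel \cite{PD}, found that the two-fold branch stops at a dumbbell pinched at the origin. Dritschel, Hmidi and Renault \cite{DHR} found that the end of the three-fold branch switches, between $\EE=3.5$ and $\EE=3.6$, from a curvilinear triangle to three touching petals. They also proved local bifurcation from the disc for every $\EE$, and a local splitting of the Kirchhoff branch for small $\EE$. We know of no rigorous result on these limiting states.

We prove here that, for every $m\geq2$ and all large $\EE$, the $m$-fold branch does reach singular patches and that all their singularities are self-contacts (Theorem \ref{thm1}). For $m=2$ we prove that every limiting state is a dumbbell (Theorem \ref{thm2}). These statements cover the full connected component, with any folds and secondary bifurcations it may have in the symmetry class. The patches are not assumed to be star-shaped.

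The proof treats the boundary as a phase interface of width $\EE^{-1}$. Formally, the curvature of such an interface obeys the modified Korteweg--de Vries equation \cite{NDS}, and rotating shapes have curvature $a+b|x|^2$, like the buckled elastic rings of \cite{FKR}. This description fails when two parts of the boundary meet, which is the situation we need to understand. We show that the limit curve is then reflected by the axes of symmetry, and that a connected neck, however thin, transmits a force bounded below by a universal constant. This bound confines the branch. We borrow from the theory of the Allen--Cahn equation the gradient bound of Modica \cite{Mod}, the stability inequality of Sternberg and Zumbrun \cite{SZ} and its planar use by Tonegawa \cite{Ton}, and force identities in the spirit of \cite{Gui,RT}. Our nonlinearity is discontinuous, so we prove the versions we need. The angular monotonicity is the counterpart of the nodal property in \cite{HMW}, and the logarithmic mechanism behind the right angles comes from \cite{AW,ASW}.

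The paper is organized as follows. Section \ref{sec:tools} collects the tools. Section \ref{sec:m} treats the $m$-fold branches and Section \ref{sec:2} the dumbbell. Section \ref{sec:conc} lists what remains open.

\section{Tools}\label{sec:tools}

\subsection{Notation}
\begin{itemize}
\item We fix $m\geq2$ and write $\delta=1/\EE$. Polar coordinates are $(r,\theta)$, $B_s$ is the disc of radius $s$ about the origin, and $\D=B_1$.
\item $\Sigma=\{r>0,\ 0<\theta<\pi/m\}$. Its sides, without the origin, are $\Lambda_0=\{\theta=0\}$ and $\Lambda_1=\{\theta=\pi/m\}$. \emph{Symmetric} means invariant under the reflections in both sides.
\item $G(x)=(2\pi\delta^2)^{-1}K_0(|x|/\delta)$ is the fundamental solution of $1-\delta^2\Delta$.
\item $\lambda_j=I_j(\EE)K_j(\EE)$ and $\Omega_m=\lambda_1-\lambda_m$. The sequence $\lambda_j$ is positive and strictly decreasing, and the single layer potential of $G$ on the unit circle multiplies $e^{ij\theta}$ by $\delta^{-2}\lambda_j$; see \cite{DHR}.
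\end{itemize}

\subsection{The boundary equation}
For a bounded open set $D$ put $\chi=2\cdot\one_D-1$ and $U=G*\chi=-1-2\EE^2\psi$. A Jordan domain rotates with angular velocity $\Omega$ when $\psi-\frac12\Omega|x|^2$ is constant on its boundary. Equivalently, for some $a\in\R$,
\begin{equation}\label{defu}
u:=U+\tfrac12\delta k=0\quad\text{on }\partial D,\qquad k=a+b|x|^2,\qquad b=2\EE^3\Omega .
\end{equation}
The function $u$ solves
\begin{equation}\label{equ}
-\delta^2\Delta u+u=\chi+g,\qquad g=\tfrac12\delta k-2\delta^3b .
\end{equation}
We have $|U|<1$. With $W=1-\chi U$, the decay of $K_0$ gives
\begin{equation}\label{decay}
W+\delta|\nabla U|\leq Ce^{-\dist(x,\partial D)/2\delta}.
\end{equation}

Let $\Sol$ be the set of \emph{regular states}. These are the pairs $(\Omega,D)$ where $D$ is a symmetric $C^1$ Jordan domain of area $\pi$, \eqref{defu} holds, and $\nabla u\neq0$ on $\partial D$. Convergence in $\Sol$ means convergence of $\Omega$ and $C^1$ convergence of the boundary. If $\nu$ is the outer normal, $\nabla U$ is the single layer potential of $-2\nu$. The Schauder estimates for such potentials show, by bootstrapping, that $\partial D$ is smooth and that $u$ is smooth up to $\partial D$ from each side. A symmetric Jordan curve meets each ray of symmetry once. Hence $\Gamma=\partial D\cap\overline\Sigma$ is an arc, which we orient from $\Lambda_1$ to $\Lambda_0$, with unit tangent $\tau$.

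Let $\Sol^*$ be the closure in $\Sol$ of the non-circular states, together with the bifurcation point $(\Omega_m,\D)$. The \emph{$m$-fold branch} $\CC_m(\EE)$ is the connected component of $(\Omega_m,\D)$ in $\Sol^*$.

\subsection{Stability in a sector}
Fix $R_*,A>1$, put $\rho=R_*+1$, and consider regular states with
\begin{equation}\label{box}
D\subset B_{R_*},\qquad b\geq0,\qquad |a|+b\leq A .
\end{equation}
From now on $\delta$ is small in terms of $m,R_*,A$. Constants $c,C$ may depend on these three numbers unless we say otherwise. We have $|g|<\frac12$ in $B_\rho$ and $u<0$ on $\partial B_\rho$, so the maximum principle gives
\begin{equation}\label{sign}
u>0\ \text{ in }D,\qquad u<0\ \text{ in }\overline B_\rho\setminus\overline D,\qquad \nu=-\nabla u/|\nabla u| .
\end{equation}
Introduce the quadratic form
\[
Q(\xi)=\int\big(\delta^2|\nabla\xi|^2+\xi^2\big)dx-\int_{\partial D}\frac{2\xi^2}{|\nabla u|}\,ds
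\]
and the function $P=-\partial_\theta u=-\partial_\theta U\in H^1_0(\Sigma)$. Differentiation of \eqref{equ} gives, for the associated bilinear form and every unit vector $e$,
\begin{equation}\label{lin}
Q(P,\xi)=0,\qquad Q(\partial_eu,\xi)=\delta b\int(x\cdot e)\,\xi\,dx .
\end{equation}
The second integral in $Q$ defines a compact self-adjoint operator on $H^1_0(\Sigma)$, normed by the first integral. Its eigenvalues depend continuously on the state. The largest one, $\mu$, is simple and has a positive eigenfunction. We call a state \emph{admissible} if it satisfies \eqref{box} and $\mu=1$. In particular $Q\geq0$ on $H_0^1(\Sigma)$ for such a state, and we refer to this as stability.

\begin{lemma}\label{adm}
Let $(\Omega,D)$ be admissible.
\begin{enumerate}
\item If $D=\D$, then $\Omega=\Omega_m$. Otherwise, after a rotation by $\pi/m$ if necessary, $P>0$ in $\Sigma$ and $r$ increases strictly along $\Gamma$.
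\item $b>0$.
\item All states of $\Sol^*$ close to $(\Omega,D)$ have $\mu=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the disc, $|\nabla u|=2\delta^{-2}(\lambda_1-\Omega)$ on the boundary. The eigenvalues are therefore $\lambda_{jm}/(\lambda_1-\Omega)$, $j\geq1$. If $D\neq\D$ then $P\not\equiv0$, and by \eqref{lin} it is an eigenfunction for $\mu=1$. So it has one sign, and $P=|\nabla u|\,x\cdot\tau$ on $\Gamma$.

(2) If $b=0$, then $U$ is constant on $\partial D$, and we use the classical moving line argument (see \cite{Fra,GPSY}). At the critical position of the line, the reflected cap lies in $D$. Suppose that it does not fill the rest of $D$. Since $G$ is radially decreasing, $U$ is then strictly smaller at each point on the side of the cap than at its mirror image, and the derivative of $U$ across the line is nowhere zero. The first fact excludes internal tangency and the second excludes orthogonality. Thus $D$ has an axis of symmetry in every direction. So $D=\D$ and $\Omega=\Omega_m>0$, a contradiction.

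(3) For nearby states in $\Sol^*$, the number $1$ is an eigenvalue, by \eqref{lin} and continuity. The second eigenvalue remains below $1$.
\end{proof}

We always make the rotation in (1). Then $\Gamma$ runs from radius $r_0\leq1$ to radius $R\geq1$. If $D\neq\D$, then $D\cap\Sigma=\{\theta<\Theta(r)\}$, where $\Theta$ is continuous, is $C^1$ on $(r_0,R)$, equals $\pi/m$ for $r\leq r_0$ and vanishes for $r\geq R$. We call the end of $\Gamma$ on $\Lambda_0$ the \emph{tip}.

Let $N=\nabla u/|\nabla u|$ where $\nabla u\neq0$, and let $\zeta$ be Lipschitz with compact support in $\Sigma$. By \eqref{lin},
\[
\sum_{i=1,2}Q(\zeta\partial_iu)=\delta^2\int|\nabla\zeta|^2|\nabla u|^2+\delta b\int\zeta^2\,x\cdot\nabla u .
\]
Subtracting $Q(\zeta|\nabla u|)\geq0$ cancels the boundary terms and gives the Sternberg--Zumbrun inequality
\begin{equation}\label{SZ}
\delta^2\int\zeta^2|\nabla u|^2|\nabla N|^2\leq\delta^2\int|\nabla\zeta|^2|\nabla u|^2+\delta b\int\zeta^2\,x\cdot\nabla u .
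\end{equation}

\subsection{A gradient bound and the stress tensor}

\begin{lemma}\label{modica}
Under \eqref{box}, $\delta|\nabla U|\leq W+C\delta$ in $B_\rho$.
\end{lemma}

\begin{proof}
For a large constant $M$ put $Z=1+M\delta-|u|$ and $F=\delta^2|\nabla u|^2-Z^2$. In $B_\rho$ we have $Z\geq M\delta/2$ and $Z=W+O(\delta)$, so it suffices to prove $F\leq0$. This holds on $\partial B_\rho$ by \eqref{decay}. Off $\partial D$,
\[
\delta^2\Delta Z=Z-h,\qquad h=M\delta-\chi g\geq M\delta/2,\qquad \delta^2|\nabla Z||\nabla h|\leq C\delta^2,
\]
with $C$ independent of $M$. Suppose that $F$ has a positive maximum, and let $e$ be the direction of $\nabla Z$ at that point.

If the point is not on $\partial D$, then $\nabla F=0$ gives $\delta^2Z_{ee}=Z$, $Z_{ee^\perp}=0$ and $\delta^2Z_{e^\perp e^\perp}=-h$. Therefore
\[
\tfrac12\delta^2\Delta F=h^2+Zh-\delta^2\nabla Z\cdot\nabla h>0
\]
for large $M$, which is impossible.

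If the point is on $\partial D$, argue on each side separately. There $e$ points out of the side considered, so $\partial_eF\geq0$. Hence $\delta^2Z_{ee}\geq Z$ and $\delta^2Z_{\tau\tau}\leq-h<0$. Since $Z_{\tau\tau}=-\chi u_{\tau\tau}$, the two limits of $u_{\tau\tau}$ have opposite signs. But they agree, because $\nabla u$ is continuous.
\end{proof}

Define
\[
T=\delta\Big(\tfrac12|\nabla U|^2I-\nabla U\otimes\nabla U\Big)+\frac{W^2}{2\delta}I,\qquad S=T-k\one_DI .
\]
Since $\delta^2\Delta U=U-\chi$, $W^2=U^2-2\chi U+1$ and $U=-\delta k/2$ on $\partial D$, we have
\begin{equation}\label{div}
\dv T=k\nabla\one_D,\qquad \dv S=-\one_D\nabla k,\qquad \tr T=W^2/\delta .
\end{equation}
The tensor $S$ is continuous. On an axis of symmetry, $T_{r\theta}=0$ and $T_{\theta\theta}=\frac12(\delta U_r^2+W^2/\delta)\geq0$. Lemma \ref{modica} gives, for every unit vector $e$,
\begin{equation}\label{pos}
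T_{ee}=\delta(\partial_{e^\perp}U)^2+\frac{W^2-\delta^2|\nabla U|^2}{2\delta}\geq\delta(\partial_{e^\perp}U)^2-C\qquad\text{in }B_\rho .
\end{equation}
Testing \eqref{div} with the field $x$ gives $\int W^2/\delta=\int_D(2a+4b|x|^2)$. Hence, by Lemma \ref{modica} and \eqref{decay},
\begin{equation}\label{energy}
\int_{\R^2}|T|\leq C_0(|a|+bR^2)+C\delta,\qquad C_0\text{ absolute.}
\end{equation}
Finally, integration of \eqref{div} over a half-plane gives
\begin{equation}\label{line}
\int_\R T_{22}(x_1,y)\,dx_1\leq C\qquad\text{for all }y,
\end{equation}
and the same holds in any rotated frame.

\section{Pinch-off of the $m$-fold branches}\label{sec:m}

\subsection{Main result}

\begin{theorem}\label{thm1}
For every $m\geq2$ there are $\EE_m,R_*,A>0$ such that the following holds for $\EE\geq\EE_m$, with $\rho=R_*+1$.
\begin{enumerate}
\item Every $(\Omega,D)\in\CC_m(\EE)$ is admissible. In particular $D\subset B_{R_*}$ and $0<\Omega\leq A\EE^{-3}$.
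\item $\CC_m(\EE)$ is not compact.
\item Let $(\Omega_n,D_n)\in\CC_m(\EE)$ have no convergent subsequence. Along a subsequence, $\Omega_n\to\Omega$, $u_n\to u$ in $C^1(\overline B_\rho)$ and $\one_{D_n}\to\one_D$ in $L^1$, where $D=\{u>0\}\cap B_\rho$ is a patch rotating with angular velocity $\Omega$. Its boundary is $\{u=0\}\cap B_\rho$ and contains a point $x_*$ with $\nabla u(x_*)=0$. Every such point is a self-contact, in the following sense.
\begin{enumerate}
\item If $x_*\neq0$ or $m=2$, then $x_*$ lies on an axis of symmetry. Near $x_*$ the boundary consists of two $C^1$ curves crossing at a right angle, and $D$ fills two opposite sectors.
\item If $x_*=0$, the $m$ innermost points of $\partial D_n$ converge to $x_*$.
\end{enumerate}
The outermost points of $\partial D$ are regular points of $u$.
\end{enumerate}
\end{theorem}

\begin{remark}
We call the pairs $(\Omega,D)$ in (3) the \emph{limiting states}. By scaling, the theorem applies for any fixed deformation length to all vortices of sufficiently large area.
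\end{remark}

The main task is to show that equality cannot occur in \eqref{box}. To this end we study, in the next three subsections, sequences of admissible states with $\delta=\delta_n\to0$. We pass to subsequences freely.

\subsection{The boundary at the deformation scale}
A \emph{blow-up} at points $x_n\in\Gamma_n$ is a $C^1_{loc}$ limit $V$ of $u_n(x_n+\delta z)$. Such limits exist by $W^{2,p}$ estimates. Since $\Delta V=0$ a.e. on $\{V=0\}$, they satisfy
\begin{equation}\label{eqV}
-\Delta V+V=\sgn V,\qquad |V|\leq1,\qquad V(0)=0,
\end{equation}
with $\sgn0=0$. If $V$ depends on one variable $s$, then $V'^2-(1-|V|)^2$ is constant. There are then three cases: $V'(0)=0$ and $V\equiv0$; $0<|V'(0)|<1$ and $V$ is periodic; or $V$ is a \emph{front} $\pm\sgn(s)(1-e^{-|s|})$.

\begin{lemma}\label{blow}
There are absolute constants $c_0,c_1>0$ with the following properties.
\begin{enumerate}
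\item $\sup_B|V|\geq c_1$ for every unit disc $B$ in the limit of the rescaled sectors. In particular $V\not\equiv0$.
\item If $\dist(x_n,\partial\Sigma)/\delta\to\infty$, then $V$ is a front.
\item If $x_n$ tends to a point of $\Lambda_0$ and $\delta\partial_ru_n(x_n)\to0$, then for every $\ell\in(0,\pi/m)$
\[
\liminf_{n}\int_0^\ell\frac{\delta}{r}\,(\partial_\theta U_n)^2\,d\theta\,\Big|_{r=|x_n|}\geq c_0 .
\]
The analogous statement holds on $\Lambda_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\sup_B|V|$ is small, and let $B'$ be the concentric disc of half the radius. As $|\Delta V|\leq2$, the gradient of $V$ is small on $B'$. Testing \eqref{equ} with a fixed bump function shows that, for large $n$, the rescaled $D_n$ and its complement each fill a definite part of $B'$. By the relative isoperimetric inequality, the rescaled boundary has length at least an absolute constant in $B'$. So $Q$ is negative on a fixed cut-off function in the variable $z$, contrary to stability.

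(2) In \eqref{SZ} take the logarithmic cut-off between the radii $\sqrt L\delta$ and $L\delta$ about $x_n$. Since $\delta|\nabla u_n|\leq C$, the right side is at most $C/\log L+o(1)$. Letting $n$ and then $L$ tend to infinity, we find that the direction of $\nabla V$ is locally constant where $\nabla V\neq0$. Through each such point there is thus a whole line, normal to $\nabla V$, on which $\nabla V$ is constant. These lines cannot cross. Hence $V$ depends on one variable.

If $V$ were periodic, with zeros $s_j$, stability would give $\int(\xi'^2+\xi^2)\geq2\sum_j\xi(s_j)^2/|V'(s_j)|$ for compactly supported $\xi$. Equality holds when $\xi$ is $V'$ restricted to the interval between two consecutive extrema. This $\xi$ would then solve the Euler--Lagrange equation, although its derivative jumps at the extrema. Together with (1), this leaves only the front.

(3) Take the axes $z_1,z_2$ along $e_r,e_\theta$. Besides \eqref{eqV}, any blow-up satisfies
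\[
\partial_1V(0)=0,\qquad \partial_2V\leq0\ \text{ for }z_2>0,\qquad \sup_{|z-(0,2)|\leq1}|V|\geq c_1 .
\]
These conditions define a compact subset of $C^1_{loc}$ which involves no parameter. For $V$ in this set, $-\partial_2V$ is a non-negative supersolution of $1-\Delta$ in the upper half-plane. If it vanished identically, $V$ would be a function of $z_1$ there with $V(0)=V'(0)=0$, hence zero. So it is positive. By compactness, $\int_0^1\partial_2V(0,z_2)^2dz_2\geq c_0>0$. On $\Lambda_1$ use $-V(z_1,-z_2)$.
\end{proof}

\subsection{The sharp-interface limit}
We may assume that $a_n,b_n,r_{0,n},R_n$ converge to $a,b,r_0,R$ and that $\Gamma_n\to\Gamma$ in the Hausdorff distance. We call $(a,b,\Gamma)$ a \emph{limit configuration}. A \emph{contact} is a point of $\Gamma\cap\partial\Sigma$ with $r_0<r<R$.

\begin{proposition}\label{limit}
Every limit configuration has the following properties.
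\begin{enumerate}
\item $\Gamma$ is either the arc of the unit circle, or the graph over $r_0\leq r\leq R$ of the continuous function $\Theta=\lim\Theta_n$ on $(0,\infty)$.
\item The components of $\Gamma\cap\Sigma$, called \emph{free arcs}, are analytic and have curvature $k$, that is, $\tau'=-k\nu$. Near each of their points, $\Gamma_n$ is a single arc converging in $C^1$.
\item If $\Gamma$ is a graph, there is a continuous function $t$ on $(0,\infty)$, vanishing outside $(r_0,R)$, such that $t(r)=\tau\cdot e_r$ on free arcs and $t(r)\geq c_0$ at contacts.
\item If $x_n\in\Gamma_n$ tends to an end point of $\Gamma$ other than the origin, then $\limsup\delta\partial_ru_n(x_n)<0$.
\end{enumerate}
\end{proposition}

The number $t(r)$ is the radial force transmitted across the circle of radius $r$.

\begin{proof}
The case of discs is immediate, so assume $D_n\neq\D$.

\emph{Step 1: inside the sector.} Let $K\subset\Sigma$ be compact and $L$ large. By Lemma \ref{blow}(2), for large $n$ the rescaled $u_n$ is $C^1$-close to a front in each disc of radius $L\delta$ centred on $\Gamma_n\cap K$. So $\Gamma_n$ crosses such a disc in one nearly straight arc, and by \eqref{energy} the length of $\Gamma_n\cap K$ is bounded. For a front, $T=\delta^{-1}e^{-2|s|}\tau\otimes\tau$ at distance $\delta|s|$ from the interface. Using \eqref{decay} outside these discs, we get
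\begin{equation}\label{weak}
T_n\,dx-\tau\otimes\tau\,ds|_{\Gamma_n}\rightharpoonup0\qquad\text{in }\Sigma .
\end{equation}

For fixed $\zeta$, the right side of \eqref{SZ} is $O(\delta)$. This follows from \eqref{energy} for the first term and from an integration by parts for the second. Thus $\int|\nabla N|^2\leq C\delta$ on the $\delta$-neighbourhood of $\Gamma_n\cap K$. Cover a subarc of length $s$, with ends $x,x'$, by a chain of about $s/\delta$ overlapping discs of radius $\delta$. The mean of $N$ on each disc is $-\nu+o(1)$. Poincar\'e's inequality on consecutive discs and the Cauchy--Schwarz inequality give
\[
|\nu(x)-\nu(x')|\leq C\sqrt s+o(1).
\]
Hence, near each point of $\Sigma$, the curve $\Gamma_n$ consists of a bounded number of arcs converging in $C^1$. Call their limits \emph{sheets}. By \eqref{div} and \eqref{weak}, for fields $X$ supported near that point,
\begin{equation}\label{firstvar}
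\sum_{\text{sheets}}\int(\tau\cdot\partial_\tau X-kX\cdot\nu)\,ds=0 .
\end{equation}
Where there is only one sheet, it therefore has curvature $k$ and is analytic.

\emph{Step 2: the radial force near a side.} Let $\TT$ be the weak limit of $\one_\Sigma T_n\,dx$. It is carried by $\Gamma$, which has zero area. By \eqref{pos} and \eqref{decay}, the negative part of $T_n$ tends to zero in $L^1$, so $\TT$ is positive semi-definite. By \eqref{line}, $\TT_{\theta\theta}$ gives no mass to $\Lambda_0\cup\Lambda_1$.

Let $\zeta(\theta)\in[0,1]$ equal $1$ on $[0,\ell/2]$ and vanish for $\theta\geq\ell$. Put $F_n(r)=\int_0^{\pi/m}T_{n,rr}\,\zeta\,r\,d\theta$. The radial component of \eqref{div} reads
\begin{equation}\label{radial}
\frac{d}{dr}\int_0^{\pi/m}S_{rr}\zeta\,r\,d\theta=\int_0^{\pi/m}\big(S_{\theta\theta}\zeta+T_{r\theta}\zeta'-2br^2\one_D\zeta\big)\,d\theta .
\end{equation}
We have $T_{r\theta}^2\leq(T_{rr}+C)(T_{\theta\theta}+C)$, and by \eqref{weak} the measure $\TT_{rr}$ gives no mass to $\{r=\varrho\}\cap\Sigma$. Consequently, for each $\varrho>0$,
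\begin{equation}\label{osc}
\lim_{\eta\to0}\limsup_{n\to\infty}\operatorname*{osc}_{|r-\varrho|\leq\eta}F_n\leq C\ell+\varrho^{-1}\TT_{\theta\theta}\big(\{r=\varrho,\ 0<\theta\leq\ell\}\big).
\end{equation}
The right side tends to zero with $\ell$. The same holds at $\Lambda_1$.

\emph{Step 3: necks.} Call a point of $\Lambda_0\cup\Lambda_1$ a \emph{neck} if, along a subsequence, it is the limit of points $x_n\in\Gamma_n$ with $\delta\partial_ru_n(x_n)\to0$. Consider a neck of radius $\varrho$, say on $\Lambda_0$. By \eqref{pos} and Lemma \ref{blow}(3),
\begin{equation}\label{neck}
\liminf F_n(|x_n|)\geq c_0-C\ell .
\end{equation}
By \eqref{osc}, if $\ell$ is small then $F_n(r)\not\to0$ for all $r$ close to $\varrho$. In view of \eqref{decay}, \emph{for all such $r$, on both sides of $\varrho$, the set $\Gamma$ has a point of radius $r$ with $\theta\leq\ell$}. In particular $r_0<\varrho<R$.

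Conversely, every point of $\Gamma\cap\Lambda_0$ with radius $\varrho<R$ is a neck. To see this, choose $r_n\to\varrho$ with $\Theta_n(r_n)\to0$, and minimize $\Theta_n(r)+(r-r_n)^2$ over $[r_{0,n},\frac12(\varrho+R)]$. The minimum tends to zero. It is therefore attained at an interior point tending to $\varrho$, where $\Theta_n\to0$ and $\Theta_n'\to0$. It remains to note that $\partial_ru_n=-\Theta_n'\partial_\theta u_n$ on $\Gamma_n$. Likewise every point of $\Gamma\cap\Lambda_1$ with radius greater than $r_0$ is a neck.

\emph{Step 4: circular pieces.} Since $r$ is monotone on $\Gamma_n$, each set $J=\Gamma\cap\{r=\varrho\}$ is connected. Call $\varrho$ \emph{exceptional} if $J$ has more than one point. By Step 1 there are at most countably many such radii. If two sheets pass through one point, the part of $\Gamma_n$ between them converges into $J$, so the radius is exceptional.

Let $\varrho$ be exceptional, and suppose that $J$ has an end point $z\in\Sigma$. Order the sheets through $z$ as they occur along $\Gamma_n$. An intermediate sheet would lie in $J$ on both sides of $z$, so there are at most two. If there are two, they cover $J$ near $z$ twice with opposite normals, and \eqref{firstvar} says that $J$ is straight. If there is one, it is analytic and contains a piece of the circle, so it stays on the circle past $z$. Both conclusions are absurd. Thus $J$ joins $\Lambda_0$ to $\Lambda_1$.

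The two ends of $J$ cannot both be necks, since by Step 3 all radii near $\varrho$ would then be exceptional. Hence $\varrho\notin(r_0,R)$. Then neither end is a neck, and Step 3 gives $\varrho=r_0=R$. The area forces $\varrho=1$. The arc is covered only once: $\Gamma_n$ can turn back only near a side, and the resulting extremum of $\Theta_n$ would produce a neck.

\emph{Step 5: conclusion.} If no radius is exceptional, $\Theta_n$ converges locally uniformly to a continuous function, and there is one sheet through each point of $\Gamma\cap\Sigma$. This proves (1) and (2). In this case $\TT_{\theta\theta}$ charges no circle. So \eqref{radial} with $\zeta\equiv1$ shows that $\int_0^{\pi/m}T_{n,rr}\,r\,d\theta$ converges locally uniformly to a continuous function $t$. Now (3) follows from \eqref{weak}, and from \eqref{neck} with $\ell\to0$.

Finally, an end point of $\Gamma$ is not a neck. In the situation of (4), $\delta\partial_ru_n$ thus stays away from zero between $x_n$ and the corresponding end of $\Gamma_n$. It is negative at that end, where $\nu=e_r$.
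\end{proof}

By (3), there is no contact near the tip, and the last free arc meets $\Lambda_0$ orthogonally. That arc is thus determined by $(a,b,R)$ through a Cauchy problem.

\subsection{A priori bounds}

\begin{proposition}\label{bounds}
There are $R_m,A_m$, depending only on $m$ and not on $R_*,A$, such that every limit configuration has $R\leq R_m$ and $|a|+b\leq A_m$.
\end{proposition}

\begin{proof}
In this proof the constants $c,C$ depend only on $m$.

\emph{The bound on $R$.} Let $X=f(r/R)\,\omega(\theta)\,r e_\theta$. Here $f\geq0$ is a fixed bump supported in $(\frac14,\frac12)$, $\omega(0)=1$ and $\omega(\pi/m)=0$. Then $|\nabla X|\leq C$ and $X\cdot\nabla k=0$. The part of $\Lambda_0$ in the support of $X$ lies in $D_n$. Testing \eqref{div} with $X$ on $\Sigma$ gives
\[
\int_{\Lambda_0}f(r/R)\,k_n\,r\,dr=\int_{\Lambda_0}f(r/R)\,T_{n,\theta\theta}\,r\,dr+\int_\Sigma S_n:\nabla X .
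\]
The first term on the right is non-negative. By \eqref{energy} we get in the limit
\[
a+\tfrac14bR^2\geq-CR^{-2}(|a|+bR^2).
\]
For large $R$ this implies $a\geq-\frac12bR^2$. Hence $\kappa=a+bR^2$, the curvature at the tip, satisfies
\[
|a|\leq\kappa,\qquad bR^2\leq2\kappa .
\]
Suppose that there are limit configurations with $R\to\infty$.

If $\kappa R\to\infty$, dilate by $\kappa$ about the tip. Since $|\nabla k|\leq4\kappa/R$ in $B_R$, the last free arc converges to a half circle. It returns to $\Lambda_0$ at a contact where $t\to0$. This contradicts $t\geq c_0$.

If $\kappa R$ is bounded, dilate by $1/R$ about the origin. The new coefficients $aR$ and $bR^3$ are bounded, so the solutions of the Cauchy problem at the tip converge. If their limit is the unit circle, the last free arc reaches $\Lambda_1$ at a contact where again $t\to0$. If not, $r$ is non-constant on every initial piece of the limit. Then the area $2m\int\Theta\,r\,dr$ is of order $R^2$, whereas it equals $\pi$.

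\emph{The bound on $(a,b)$ for a graph.} Put $\alpha=\pi/(4mR_m^2)$. By the area constraint, $\Theta(r)>2\alpha$ for some $r\geq\frac12$. So there is a piece $J$ of a free arc, contained in $\{r\geq\frac12,\ \alpha\leq\theta\leq2\alpha\}$, along which $\theta$ goes from $2\alpha$ to $\alpha$. On $J$ set $w=x\cdot\tau=rr'$ and $p=x\cdot\nu=-r^2\theta'$, where primes are derivatives in arc length. Then
\[
w'=1-kp,\qquad p'=kw,\qquad w''+(k^2+2bp)\,w=0 .
\]
The second equation shows that $p$ is a polynomial of degree at most two in $r^2$. Thus $\theta'$ changes sign at most twice, and the length of $J$ is at most $C$. The function $w\geq0$ is a non-trivial solution of the third equation, so it is positive. With $\zeta=\sin(\pi(\theta-\alpha)/\alpha)$ it follows that
\[
\int_J(k^2+2bp)\,\zeta^2\,ds\leq\int_J\zeta'^2\,ds\leq C .
\]
Let $Y(\theta)=\int_\alpha^\theta\zeta^2\,d\theta$. Integrating by parts and using that $r$ increases,
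\[
\int_Jp\,\zeta^2\,ds=-\int_Jr^2\,dY\geq\tfrac14Y(2\alpha)=\frac\alpha8 .
\]
Also $\int_J\zeta^2ds\geq\alpha/4$. Hence $b\leq C$, and $|k|\leq C$ somewhere on $J$, which bounds $a$.

\emph{The bound on $(a,b)$ for the circle.} Here $a+b=1$. Divide \eqref{SZ} by $\delta$, and take $\zeta$ equal near the circle to a function $\zeta(\theta)$ of compact support in $(0,\pi/m)$. By Lemma \ref{modica}, $\delta|\nabla u_n|^2\leq2\tr T_n+o(1)$. Also $u_n\to2\cdot\one_\D-1$ in $L^1_{loc}$. By \eqref{weak} we obtain $0\leq2\int\zeta'^2d\theta-2b\int\zeta^2d\theta$, so $b\leq m^2$.
\end{proof}

\subsection{Continuation}
Fix $R_*=R_m+1$ and $A=A_m+m^2+2$.

\begin{proof}[Proof of Theorem \ref{thm1}(1)]
At $(\Omega_m,\D)$, the expansions of the Bessel functions at infinity give $b\to(m^2-1)/2$ and $a+b\to1$. So this state is admissible for large $\EE$. By Proposition \ref{bounds}, for large $\EE$ every admissible state has $R<R_*$ and $|a|+b<A$. With Lemma \ref{adm}(2),(3), this shows that admissibility is an open condition in $\Sol^*$. It is also closed, so it holds on all of $\CC_m(\EE)$.
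\end{proof}

In the rest of this section $\EE$ is fixed.

\begin{proof}[Proof of Theorem \ref{thm1}(2)]
Let $\mathcal O$ be the open set of symmetric $v\in C^1(\overline B_\rho)$ such that $v<0$ on $\partial B_\rho$, zero is a regular value, and $D_v=\{v>0\}$ is a Jordan domain. Define
\[
\Phi(b,v)=w-w(0)+v(0)+|D_v|-\pi,\qquad w=2G*\one_{D_v}+\tfrac12\delta b|x|^2 .
\]
This map is continuous and compact. Near $\CC_m(\EE)$, its fixed points correspond homeomorphically to regular states, with $v=u$.

We compute the fixed point index of the disc for $\Omega$ near $\Omega_m$. Near that solution $D_v=\{r<1+\eta(\theta)\}$, and $\Phi(b,\cdot)$ factors through the continuous map $v\mapsto(\eta,v(0))$, with $\eta$ in the space of continuous symmetric functions on the circle. By the commutativity property of the index \cite{GD}, we may use the induced compact map on the pairs $(\eta,v(0))$.

This map is differentiable at the disc. Indeed, up to $o(\|\eta\|_\infty)$ in the uniform norm, the variation of $G*\one_{D_v}$ is the single layer potential of $\eta$, whose H\"older norm is $O(\|\eta\|_\infty)$. Moreover, the variation tends to zero in $C^1$. The derivative multiplies $\cos jm\theta$ by $\lambda_{jm}/(\lambda_1-\Omega)$ for $j\geq1$. On the two remaining coordinates, the mean of $\eta$ and $v(0)$, it is a matrix
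\[
E=\begin{pmatrix}*&1/|\nabla u|\\ 2\pi&1\end{pmatrix},\qquad \det(I-E)=-2\pi/|\nabla u|<0 ,
\]
where $|\nabla u|$ is taken on the unit circle. So exactly one simple eigenvalue crosses $1$ at $\Omega=\Omega_m$, and the index changes sign.

By Rabinowitz's alternative \cite{Rab}, if $\CC_m(\EE)$ were compact it would contain a disc with $\Omega\neq\Omega_m$. Part (1) and Lemma \ref{adm}(1) exclude this.
\end{proof}

\subsection{The limiting states}

\begin{proof}[Proof of Theorem \ref{thm1}(3)]
\emph{Step 1: convergence.} Along a subsequence the parameters converge, $\chi_n\rightharpoonup\chi$ weakly-$*$, and $u_n\to u$ in $C^1_{loc}$. Equation \eqref{equ} holds in the limit. In $\Sigma$ we have $P\geq0$ and $(1-\delta^2\Delta)P=-\partial_\theta\chi\geq0$. So either $P>0$ in $\Sigma$ or $u$ is radial.

Suppose that $u$ is radial and $r_0<R$. Then $u=0$ on the annulus $r_0<r<R$, where $\nabla u_n\to0$ and $\chi_n\rightharpoonup-g\in(-\frac12,\frac12)$. As in Lemma \ref{blow}(1), this contradicts stability. If $u$ is radial and $r_0=R$, the limit is the disc, which is regular by Hopf's lemma. The sequence then converges in $\Sol$, contrary to the assumption.

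Hence $P>0$. The zero set of $u$ is then negligible, and $\chi=\sgn u$ in $B_\rho$. Since $|g|<1$, the strong maximum principle shows that $u$ changes sign near each of its zeros in $B_\rho$. So these zeros form $\partial D$. The velocity in the rotating frame is a multiple of $\nabla^\perp u$, and $\dv(\one_D\nabla^\perp u)=\dv\nabla^\perp(\one_Du)=0$. Thus $D$ is a rotating patch.

If $\nabla u\neq0$ on $\partial D$, the sequence converges in $\Sol$. So there is a point $x_*$ as in the statement. Because $P>0$, every such point lies on an axis of symmetry. If $x_*=0$ then $r_0=0$, since $u\geq0$ in $B_{r_0}$. This proves (b).

\emph{Step 2: expansion at $x_*$.} Assume $x_*\in\Lambda_0$, or $x_*=0$ and $m=2$. The case $x_*\in\Lambda_1$ follows on replacing $u$ by $-u$ and exchanging the sides. Near $x_*$ we have $-\delta^2\Delta u=\sgn u+h$, where $h$ is Lipschitz and $|h(x_*)|<1$. Put $u_s(z)=s^{-2}u(x_*+sz)$, and for a fixed small $s_0$ let
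\[
M(s)=\frac1{4\pi\delta^2}\int_{s<|y|<s_0}\sgn u(x_*+y)\,\frac{y_1^2-y_2^2}{|y|^4}\,dy .
\]
Write $u$ as a logarithmic potential plus a harmonic function, and expand the kernel to second order. Using $u(x_*)=0$, $\nabla u(x_*)=0$ and evenness in $x_2$, we find that
\begin{equation}\label{expand}
u_s-M(s)(z_1^2-z_2^2)\quad\text{is bounded in }C^{1,1/2}_{loc}\text{ as }s\to0 .
\end{equation}
Since $P\geq0$, the function $M$ is bounded below.

\emph{Step 3: $M$ is unbounded.} Otherwise $u_s\to u_0$ in $C^1_{loc}$ along a sequence $s\to0$. Let $H=I_m(r/\delta)\sin m\theta$, a positive solution of $(1-\delta^2\Delta)H=0$ in $\Sigma$, and put
\[
\beta(s)=\inf\{P/H:\ x\in\Sigma,\ |x-x_*|<s\}.
\]
By Hopf's lemma on $r=\rho$ and the maximum principle, $\beta>0$. As $s$ decreases, $\beta(s)$ increases. It has a finite limit $\beta_0$, by \eqref{expand}.

Let $P_0,H_0$ be the limits of $s^{-d}P(x_*+sz)$ and $s^{-d}H(x_*+sz)$, with $d=1$ if $x_*\neq0$ and $d=2$ if $x_*=0$. They are defined on a half-plane or a quadrant, where $P_0-\beta_0H_0$ is non-negative and superharmonic. Suppose that it is positive. Then the supersolution $P-\beta(s)H\geq0$ is at least $cs^d$ on an interior disc of radius $cs$. By comparison, $\beta(s/2)\geq\beta(s)+c'$ along the sequence, which is impossible. So $P_0=\beta_0H_0$ is positive and harmonic.

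Now $P_0$ is a negative multiple of $\partial_2u_0$ if $d=1$, and of $\partial_\theta u_0$ if $d=2$. So $u_0$ is strictly monotone along vertical lines, respectively circles, and $-\delta^2\Delta u_0=\sgn u_0+h(x_*)$. As $P_0$ is harmonic, $\sgn u_0$ is constant along the same curves. Hence $u_0$ has no zero in the open half-plane or quadrant. By symmetry, it is either non-negative and strictly superharmonic in the plane, or non-positive and strictly subharmonic. Both contradict $u_0(0)=0$.

\emph{Step 4: the crossing.} When $M(s)$ is large, \eqref{expand} shows that $\sgn u_s=\sgn(z_1^2-z_2^2)$ on most of the annulus $\frac12<|z|<1$. Then $M(s/2)-M(s)$ is close to $\log2/(\pi\delta^2)>0$. Since $sM'(s)$ is bounded, Step 3 and iteration give $M(s)\to+\infty$. Thus $u_s/M(s)\to z_1^2-z_2^2$ in $C^1_{loc}$, which proves (a).

At such a crossing on $\Lambda_0$, the function $u$ is positive along the axis on both sides. But $u\leq0$ on $\Lambda_0$ for $R\leq r\leq\rho$. So the tip is a regular point.
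\end{proof}

\section{The dumbbell at the end of the two-fold branch}\label{sec:2}

We now take $m=2$, so that $\Sigma$ is the first quadrant and $r_0$ is the half-width of the waist.

\subsection{Main result}

\begin{theorem}\label{thm2}
There are $\EE_0,c,C>0$ such that, for $\EE\geq\EE_0$, the branch $\CC_2(\EE)$ has limiting states and each of them is a dumbbell. More precisely, up to a rotation by $\pi/2$,
\[
D=D_+\cup(-D_+),\qquad c\leq\EE^3\Omega\leq C,
\]
where $D_+\subset\{x_1>0\}$ is a Jordan domain whose closure meets the $x_2$-axis only at the origin. Its boundary is smooth except for a right angle at the origin. Along $\CC_2(\EE)$, the number $r_0$ takes every value in $(0,1]$.
\end{theorem}

We first show that the limit curves of the branch have no contacts. This confines the singularities to a small neighbourhood of the origin. There we propagate two monotonicity properties along the branch.

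\subsection{The limit curves have no contacts}
On a free arc write $\tau=(\cos\varphi,\sin\varphi)$, so that $\varphi'=-k$. Since $r$ is non-decreasing, we may take $|\varphi-\theta|\leq\pi/2$. The total length of the free arcs is bounded, by \eqref{energy} and \eqref{weak}.

\begin{lemma}\label{facts}
In every limit configuration the following holds.
\begin{enumerate}
\item $b\geq c-Cr_0$.
\item At a contact with $t<1$, one free arc ends and another begins, and their tangents are mirror images in the side.
\item $\Gamma$ contains no segment of $\Lambda_0$ on which $k<0$.
\item No free arc on which $k<0$ has its outer end on $\Lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $\Lambda_1$ we have $T_{11}\geq W|\partial_2U|\geq(1-|U|)|\partial_2U|$, and $U$ passes from $O(\delta)$ to $-1$. Integration of \eqref{div} over $\Sigma$ gives
\[
\frac12-o(1)\leq\int_{\Lambda_1}T_{n,11}\,dr=\int_0^{r_{0,n}}k_n\,dr+2b_n\int_{D_n\cap\Sigma}x_1\,dx .
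\]

(2) We first show that $t\geq1$ at almost every contact radius. Let $Z$ be a compact set of radii of contacts, say on $\Lambda_0$. By \eqref{line}, $W_n\to0$ in $L^2(\Lambda_0)$. So along a subsequence, for almost every $r\in Z$, the function $U_n$ tends to $1$ at $\theta=0$ and to $-1$ at $\theta=\ell$. By \eqref{div} and \eqref{pos},
\[
\int_0^\ell\big(T_{rr}+\tfrac12T_{\theta\theta}+C\big)\,r\,d\theta\geq\frac12\int_0^\ell\Big(\frac{\delta U_\theta^2}{r^2}+\frac{W^2}\delta\Big)r\,d\theta\geq\int_0^\ell(1-|U|)|U_\theta|\,d\theta\geq1-o(1).
\]
Integrate over $Z$ and recall that $\TT_{\theta\theta}(\Lambda_0)=0$. Letting $n\to\infty$ and $\ell\to0$ gives $\int_Zt\,dr\geq|Z|$, as claimed.

Near a contact with $t<1$, the contact radii thus form a null set. A free arc with an end near this contact meets the side at an angle bounded below. It has bounded curvature, and $r'=t\geq c_0/2$ there, so its radial extent is bounded below. Hence the contact is isolated. The reflection law follows from the continuity of $t$.

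(3) Test \eqref{div} on $\Sigma$ with $X=f(x_1)\zeta(x_2)e_2$. Here $f\geq0$ is supported inside the segment, $\zeta(0)=1$, and $\zeta$ has small support. On the segment $\TT_{22}=0$, and so $\TT_{12}=0$ by positivity. Also $\one_{D_n}\to0$ a.e. on the support of $X$. Only the boundary term remains, and $\int_{\Lambda_0}f\,(T_{n,22}-k_n)\to0$. As $T_{n,22}\geq0$ on $\Lambda_0$, we get $\int fk\geq0$.

(4) Along such an arc $\varphi$ increases, is at least $-\pi/2$, and has a non-positive final value. So $x_2$ decreases. The arc must then begin on $\Lambda_1$, where $\tau\cdot e_r=\sin\varphi<0$. This contradicts the monotonicity of $r$.
\end{proof}

Let $\LL$ be the set of limit configurations of states in $\CC_2(\EE_n)$ with $\EE_n\to\infty$. It is compact, by a diagonal argument. Let $\LL_0$ consist of those without contacts. For these, $\Gamma$ is the closure of a single free arc joining $(0,r_0)$ to $(R,0)$. If $r_0>0$, it leaves $\Lambda_1$ orthogonally. If $r_0=0$, it leaves the origin at some angle $\varphi=\gamma\in[0,\pi/2]$.

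\begin{proposition}\label{nocontact}
$\LL=\LL_0$. Moreover, if $r_0=0$, then either $0<\gamma<\pi/2$, or $\gamma=0$ and $a<0$.
\end{proposition}

\begin{proof}
\emph{Tangency to the vertical axis.} Suppose that the curve $\Gamma$ of an element of $\LL$ is a single smooth arc of curvature $k$, tangent to the $x_2$-axis at $(0,y)$ with $y\geq0$. At that point $\varphi=\pi/2$ and $k\geq0$. From there to the tip, $k$ is positive and non-decreasing, and $\varphi$ decreases to $-\pi/2$. Regarding $k$ as a function of $\varphi$, we get
\[
-y=\int_0^{\pi/2}\Big(\frac1{k(\varphi)}-\frac1{k(-\varphi)}\Big)\sin\varphi\,d\varphi\geq0 .
\]
Hence $y=0$ and $b=0$, contrary to Lemma \ref{facts}(1). In particular $\gamma<\pi/2$ in $\LL_0$. If $\gamma=0$, the arc can enter $\Sigma$ only if $a<0$.

\emph{$\LL_0$ is closed.} A limit of curves from $\LL_0$ is a single smooth arc of curvature $k$, so any contact is tangential. We have just excluded this on $\Lambda_1$. At a tangential contact on $\Lambda_0$ we have $k\leq0$. As $k$ is non-decreasing and not identically zero, $k<0$ on the preceding free arc. This contradicts Lemma \ref{facts}(4).

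\emph{$\LL_0$ is open in $\LL$.} Let configurations $(a^j,b^j,\Gamma^j)$ with contacts converge to an element $(a,b,\Gamma)$ of $\LL_0$, and let $z_j$ be the outermost contact of $\Gamma^j$. By continuous dependence in the Cauchy problem at the tip, $z_j$ tends to the initial point of $\Gamma$, and the outgoing tangents converge. If $r_0>0$ this gives $t(|z_j|)\to0$, which is impossible. So $r_0=0$ and $z_j\to0$.

Suppose that $0<\gamma<\pi/2$. Then $t(|z_j|)$ is close to $\cos\gamma$ or to $\sin\gamma$, and Lemma \ref{facts}(2) applies. The incoming tangent is close to $(\cos\gamma,-\sin\gamma)$ if $z_j\in\Lambda_0$, and to $(-\cos\gamma,\sin\gamma)$ if $z_j\in\Lambda_1$. Follow the incoming arc backwards. It has bounded curvature, so it meets the other side after a length $O(|z_j|)$, with almost the same tangent. There $\tau\cdot e_r<0$, which is impossible.

Suppose that $\gamma=0$. Then $z_j\in\Lambda_0$, since otherwise $t(|z_j|)\to0$. As $a<0$, the curvature of $\Gamma^j$ is negative for $r\leq|z_j|$. By Lemma \ref{facts}(3), some free arc in this region has its outer end on $\Lambda_0$. This contradicts Lemma \ref{facts}(4).

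\emph{Conclusion.} The compact sets $\LL_0$ and $\LL\setminus\LL_0$ have neighbourhoods with disjoint closures. For large $\EE$, the connected set of triples $(a,b,\Gamma)$ coming from $\CC_2(\EE)$ lies in their union. It meets the first neighbourhood, because it contains the disc. So it lies in the first, and $\LL=\LL_0$.
\end{proof}

\subsection{Monotonicity at the waist}

\begin{proposition}\label{waist}
There are $0<\eta<\sigma$ such that, for large $\EE$, every state of $\CC_2(\EE)$ with $r_0\leq\eta$ satisfies $b\geq c$ and
\[
\partial_1u>0\ \text{ in }\Pi=\{0<x_1\leq2\sigma\},\qquad \nu_2>0\ \text{ on }\Gamma\cap\{x_1\leq2\sigma\}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{nocontact} and compactness, there is $\sigma<\frac14$ such that $0<\varphi<\pi/2$ on $\Gamma\cap\{0<x_1\leq4\sigma\}$ for all elements of $\LL$ with $r_0=0$. Choose $\eta<\sigma$ so small that the elements with $r_0\leq\eta$ satisfy
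\begin{equation}\label{angles}
b\geq2c,\qquad|\varphi|<\pi/2\ \text{ for }x_1\leq4\sigma,\qquad\varphi>0\ \text{ for }\sigma\leq x_1\leq3\sigma .
\end{equation}
For large $\EE$, the states with $r_0\leq\eta$ then have $b\geq c$, and $\nu_1<0$ on $\partial D\cap\{\sigma\leq x_1\leq3\sigma\}$.

We show that each of the two properties holds when $\eta/2\leq r_0\leq\eta$, and is open and closed among the states with $r_0\leq\eta$. It follows that the condition ``$r_0\geq\eta/2$ or the property holds'' is open and closed in $\CC_2(\EE)$. It is therefore satisfied everywhere on the branch.

\emph{Step 1: the sign of $\partial_1u$.} We have $\partial_1u=\delta bx_1+G*\partial_1\chi$, and $\partial_1\chi\geq0$ for $\sigma<x_1<3\sigma$. On the line $x_1=2\sigma$, a smooth cut-off shows that the rest of $\partial_1\chi$ contributes $O(e^{-c/\delta})$. So $\partial_1u>0$ on this line. At a fixed distance from $\partial D$ we have $|\partial_1U|\leq e^{-c/\delta}|x_1|$, because $\partial_1U$ is odd in $x_1$. So $\partial_1u>0$ at such points with $x_1>0$.

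Let $\xi$ be the negative part of $\partial_1u$ in $\Pi$, extended by zero. It lies in $H^1$ and has compact support. By \eqref{lin},
\begin{equation}\label{Qneg}
Q(\xi)=-\delta b\int x_1\,\xi\,dx<0\qquad\text{unless }\xi=0 .
\end{equation}
If $\eta/2\leq r_0\leq\eta$, Proposition \ref{nocontact} keeps $\Lambda_0\cap\Pi$ at a fixed distance from $\partial D$. Then $\xi|_\Sigma\in H_0^1(\Sigma)$, and stability gives $\xi=0$.

The condition $\xi=0$ is closed. It implies $(1-\delta^2\Delta)\partial_1u\geq\delta bx_1$ in $\Pi$, and hence $\partial_1u>0$ in $\Pi$. For nearby states, $\xi$ is therefore supported in an arbitrarily thin strip along the $x_2$-axis. On such a strip $Q\geq0$, by the trace and Poincar\'e inequalities. So $\xi=0$ by \eqref{Qneg}, and the condition is open.

\emph{Step 2: the sign of $\nu_2$.} It suffices to prove the following for large $\EE$: if $r_0\leq\eta$, and if either $r_0\geq\eta/2$ or $\nu_2\geq0$ on $\Gamma\cap\{x_1\leq2\sigma\}$, then $\partial_2u<0$ on $\Gamma\cap\{x_1\leq2\sigma\}$. Suppose that this fails for a sequence $\delta\to0$, at points $x_n=(\alpha_n,\beta_n)$.

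A limit point of $x_n$ cannot lie in $\Sigma$, by \eqref{angles}. It cannot lie on $\Lambda_1$, by Proposition \ref{limit}(4). Hence $x_n\to0$ and $r_{0,n}\to0$. By assumption and by Step 1, $\chi_n$ is then non-increasing in $x_2$ and non-decreasing in $x_1$ on $\Pi\cap\Sigma$. Let $V$ be a blow-up at $x_n$, in Cartesian axes.

We claim that $V$ depends on $z_2$. If not, then by Lemma \ref{blow}(1) it is a front or a periodic function of $z_1$, and it changes sign. As $u_n>0$ on the $x_1$-axis near the origin, this forces $\beta_n/\delta\to\infty$. If $\alpha_n/\delta$ were bounded, $V$ would be even about a vertical line and monotone on one side of it, which is false in both cases. So $\alpha_n/\delta\to\infty$ too, and $V$ is a vertical front.

Put $s=\alpha_n+\beta_n$ and integrate \eqref{div} over the triangle $\Sigma\cap\{x_1+x_2<s\}$. With $J$ its hypotenuse,
\[
\int_0^sT_{11}(0,y)\,dy=\frac1{\sqrt2}\int_J(T_{11}+T_{12})+O(s).
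\]
By the two monotonicity properties and symmetry, a point of $J$ at distance $d$ from $x_n$ is at distance at least $d/\sqrt2$ from $\partial D_n$. For a vertical front $T_{11}=T_{12}=0$. So the right side tends to zero, by \eqref{decay} and dominated convergence. On the other hand $U_n(0,s)\to-1$, and the left side is at least $\frac12-o(1)$, as in Lemma \ref{facts}(1). This proves the claim.

It follows that $\sgn V$ depends on $z_2$. The measure $-\partial_2\chi_n$ is non-negative in $\{|x_1|<2\sigma,\ x_2>0\}$. It thus has mass at least $c'\delta$ in a region within $O(\delta)$ of $x_n$ and at height at least $c'\delta$, for some $c'>0$ independent of $n$. Represent the odd function $\partial_2U_n$ by the Dirichlet Green function of $1-\delta^2\Delta$ in the upper half-plane. This gives, for some $c''>0$,
\[
-\partial_2u_n(x_n)\geq c''\delta^{-1}\min(1,\beta_n/\delta)-e^{-c/\delta}\beta_n-\delta b_n\beta_n>0
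\]
for large $n$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Limiting states exist by Theorem \ref{thm1}. By Proposition \ref{nocontact}, Lemma \ref{blow}(2) and Proposition \ref{limit}(4), for large $\EE$ all states of $\CC_2(\EE)$ satisfy $\delta|\nabla u|\geq c$ on $\partial D\setminus B_{\eta/2}$.

Fix such an $\EE$ and a limiting state. Its singular points lie in $\overline B_{\eta/2}$. So the approximating states eventually have $r_0\leq\eta$, and Proposition \ref{waist} applies to them. In the limit, $c\leq b\leq A$. The strong maximum principle gives $\partial_1u>0$ for $0<x_1<2\sigma$, so there is no singular point on $\Lambda_0$. Also, $\one_D$ is non-increasing in $x_2$ on $\Pi\cap\Sigma$. This rules out a crossing on $\Lambda_1$, at which $D$ would fill the two sectors to the left and to the right of the axis.

The origin is therefore the only singular point. By Theorem \ref{thm1}(3) it is a right-angled crossing, and $r_{0,n}\to0$. We have $u\geq0$ on $\Lambda_0\cap B_R$ and $u\leq0$ on $\Lambda_1\cap B_\rho$. Both inequalities are strict, since a zero would be a singular point. As $P>0$, we conclude that
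\[
D\cap\{x_1>0\}=\{0<r<R,\ |\theta|<\Theta(r)\},\qquad0<\Theta<\pi/2 .
\]
This is the required domain $D_+$. Away from the origin its boundary is a regular level set of $u$, and it is smooth by the local form of the bootstrap in Section \ref{sec:tools}. Finally, $r_0$ is continuous on the connected set $\CC_2(\EE)$, equals $1$ at the disc, and has infimum $0$. \qed

\section{Conclusions}\label{sec:conc}

When the deformation length is small, every $m$-fold branch of QGSW V-states issuing from the disc ends by self-contact, and the two-fold branch ends at a dumbbell. The mechanism is a balance of forces. A neck which is still open transmits a definite tension. A lobe far from the centre would be almost circular and could not sustain it, so the patch pinches before it can elongate.

The threshold on $\EE$ comes from compactness and is not explicit. The computations of \cite{PD,DHR} indicate a dumbbell for every $\EE>0$, and we do not prove this for small or moderate $\EE$. Nor do we prove that the limiting state is unique. For $m\geq3$ we have not located the self-contact on the axes; in particular, it remains to show that the three-fold branch pinches exactly at the origin. The separated three-fold branch found numerically in \cite{DHR} is also outside the scope of this paper.

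\end{document}
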